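\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{esint}
\usepackage[margin=2.4cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title[Anomalous scaling without a small parameter]{A supercritical drift-diffusion equation:\\ anomalous scaling without a small parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a passive scalar in a time-independent, divergence-free planar drift whose
stream function is a fractional Brownian field of Hurst exponent $\gamma$.
For every $0<\gamma\le\frac12$ and every P\'eclet number, we prove that the scalar is intermittent.
Its second structure function has the Obukhov--Corrsin exponent $2-\gamma$, all others
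deviate from the dimensional prediction by a power law, and the dissipation concentrates on a
set of dimension less than two. Earlier results of this kind require $\gamma$ to vanish or to be small.
Our proof replaces perturbation theory by the geometry of stream lines.
\end{abstract}

\maketitle

\section{Introduction and main results}

Morfe, Otto and Wagner \cite{MOW24} showed that the expected position of a particle in a
critically correlated Gaussian drift is intermittent, by coupling it to the diffusion on $\mathbf{SL}(2)$.
In their setting every single scale is a small perturbation of diffusion, and the effect is logarithmic.
We show that intermittency persists, as a power law, when convection and effective diffusion are
comparable on all scales, as they are in turbulence.

\subsection{The Gaussian ensemble of drifts $b$, and the harmonic coordinate $u$}
We fix $\gamma\in(0,\frac12]$ and implement the large-scale cut-off by a period $L\ge2^{10}$,
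which we take to be a power of two. The periodic fractional Brownian field is
\begin{align*}
\psi(x)=\frac1L\sum_{0\ne k\in\frac{2\pi}{L}\mathbb{Z}^2}|k|^{-1-\gamma}\xi_k\,e^{ik\cdot x},
\end{align*}
where the $\xi_k$ are standard complex Gaussians, independent up to $\xi_{-k}=\bar\xi_k$.
We write $\psi=\psi_<+\psi_>$, where $\psi_<$ collects the modes with $|k|\le1$, and consider
\begin{align*}
dX=b(X)dt+\sqrt2\,dW,\qquad b=\varepsilon\nabla^\perp\psi_<,\qquad\nabla^\perp=(-\partial_2,\partial_1).
\end{align*}
The P\'eclet number $\varepsilon>0$ is arbitrary. For $\gamma=0$ this would be a periodic version of the
ensemble of \cite{MOW24}. By a \emph{solution} in a closed set we mean a smooth function with
\begin{align}\label{eq}
\triangle u+b\cdot\nabla u=0
\end{align}
in a neighborhood of that set. The \emph{harmonic coordinate} is the solution in $\mathbb{R}^2$ for which
$u-x_1$ is periodic. It is unique up to a constant, and it is the steady state of a passive scalar with unit
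mean gradient. The effective diffusivity of $X$ in direction $e_1$ and the structure functions are
\begin{align*}
\lambda_L=\fint_{[0,L]^2}|\nabla u|^2
\qquad\mbox{and}\qquad
S_p(r)=\E\fint_{|x|\le r}dx\,|u(x)-u(0)|^p .
\end{align*}

\subsection{The dimensional prediction, and its failure in the perturbative regime}
Heuristically, the effective diffusivity on scale $r$ is $r^\gamma$, see \cite{BG}. If the flux of scalar variance
through the scales is constant and evenly spread in space, as in the theory of Obukhov and Corrsin, then
increments of $u$ over a distance $r$ have size
\begin{align*}
s(r):=r^{1-\frac\gamma2}L^{\frac\gamma2},
\end{align*}
and $S_p$ is comparable to $s^p$. Anomalous scaling is the failure of this prediction by a power of $L/r$;
see \cite{FGV} for the physical background.

\medskip

For $\gamma=0$ the effective diffusivity $\lambda$ grows like $\sqrt{\ln L}$, see \cite{CMOW,ABK24}.
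Building on \cite{OW24}, it is shown in \cite{MOW24} for $\varepsilon\ll1$ that $p$-th moments of squared difference
quotients grow at least like $\lambda^{1+\frac32(p-1)}$. The diffusion on $\mathbf{SL}(2)$ suggests the sharp exponent
$\frac12p(p+1)$; see \cite{MOW25,KOW} for higher dimensions.
For sufficiently small $\gamma>0$, Armstrong, Bou-Rabee and Kuusi \cite{ABK26} established the law $r^\gamma$.
Armstrong and Zahedi \cite{AZ} then proved anomalous scaling and confirmed this exponent to leading order in $\gamma$.
They also report companion results on the dimension of the dissipation.
The papers \cite{ABK26,AZ} cover all dimensions and non-Gaussian fields. They rest on the fact that the
renormalized P\'eclet number, which is of order $\sqrt\gamma$, is small.
We know of no earlier proof of anomalous scaling for this model outside that regime.

\subsection{The main results and consequences}
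We write $A\lesssim B$ if $A\le CB$ with $C$ depending on $\gamma$ only, and list further dependencies as subscripts.

\begin{theorem}\label{thm:1}
For every $\gamma\in(0,\frac12]$ there is $\kappa=\kappa(\gamma)>0$ such that the following holds for all $\varepsilon>0$
and $1\le r\le L$. Quadratic quantities follow the dimensional prediction: for all $k\in\mathbb{N}$ and $\delta>0$,
\begin{gather}
\E(\lambda_L/L^\gamma)^k+\E(L^\gamma/\lambda_L)^k\lesssim_{\varepsilon,k}1,\label{m1}\\
(r/L)^{\delta}\lesssim_{\varepsilon,\delta}S_2(r)/s(r)^2\lesssim_{\varepsilon,\delta}(L/r)^{\delta}.\label{m2}
\end{gather}
All other structure functions are finite and anomalous:
\begin{align}
S_p(r)/s(r)^p&\lesssim_{\varepsilon,p}(r/L)^{\kappa p(2-p)}&&\mbox{for }0<p<2,\label{m3}\\
S_p(r)/s(r)^p&\gtrsim_{\varepsilon,p}(L/r)^{\kappa(p-2)}&&\mbox{for }2<p<\infty.\label{m4}
\end{align}
Moreover, for $1<p<\infty$,
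\begin{align}\label{m5}
\E|\nabla u|^{2p}\gtrsim_{\varepsilon,p}L^{\kappa(p-1)}\big(\E|\nabla u|^2\big)^p .
\end{align}
\end{theorem}

In particular, the flatness $S_4/S_2^2$ grows at least like $(L/r)^\kappa$.
The anomaly is a property of the drift rather than of the boundary condition:
one thin set carries the dissipation of all solutions.

\begin{theorem}\label{thm:2}
Let $\gamma,\kappa,\varepsilon$ be as above. Let $1\le r\le R\le L$ be powers of two and let $P_0$ be a dyadic square of side $R$.
There is a union $\mathcal{E}\subset P_0$ of dyadic squares of side $r$, determined by $\psi$, such that
$\E|\mathcal{E}|\lesssim_\varepsilon(r/R)^\kappa|P_0|$ and, almost surely,
\begin{align*}
\int_{P_0\setminus\mathcal{E}}|\nabla u|^2\lesssim\Big(\frac rR\Big)^\kappa\int_{P_0}|\nabla u|^2
\qquad\mbox{for every solution $u$ in $P_0$}.
\end{align*}
\end{theorem}

After rescaling to the unit torus, $L\uparrow\infty$ is the limit of vanishing molecular diffusivity.
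The dissipation survives in this limit and becomes singular.

\begin{corollary}\label{cor:1}
For the harmonic coordinate, the random measures $L^{-\gamma}|\nabla u(Lx)|^2dx$ on the unit torus are tight.
Every limit in law as $L\uparrow\infty$ is almost surely nonzero and carried by a set of Hausdorff dimension at most $2-\kappa$.
\end{corollary}

Our $\kappa$ is far from optimal. For $p\ne2$ we do not show that $S_p$ has a scaling exponent, let alone compute it.
The proof is two-dimensional and leaves $\gamma>\frac12$ open; the restriction is essential only in \eqref{cover}.

\subsection{The conjugate function $v$, and the expulsion of dissipation from vortices}\label{ss:v}
With $\nu=1/\varepsilon$ and $g=\psi_<$, equation \eqref{eq} reads
\begin{align}\label{eqg}
\nu\triangle u+\nabla^\perp g\cdot\nabla u=0 .
\end{align}
For a solution $u$ we set
\begin{align*}
\mu(A)=\nu\int_A|\nabla u|^2\qquad\mbox{and}\qquad\omega(A)=\osc_Au .
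\end{align*}
\emph{Rescaling by $R$} replaces $(u,g,\nu)$ by $(u(R\,\cdot),R^{-\gamma}g(R\,\cdot),R^{-\gamma}\nu)$.
It multiplies $\mu$ by $R^{-\gamma}$ and turns $\psi$ into the field of period $L/R$.

\medskip

On a square, \eqref{eqg} means that there is a conjugate function $v$ with
\begin{align}\label{conj}
\nabla v=g\nabla u+\nu\nabla^\perp u,\qquad\mbox{so that}\qquad du\wedge dv=d\mu .
\end{align}
This is the classical duality for planar conductors, see for instance \cite{AN}. Since
$\nabla u=(g\nabla v-\nu\nabla^\perp v)/(g^2+\nu^2)$ is curl-free, $v$ solves an elliptic equation without zero-order term.
Hence it obeys the maximum principle. So does $v-cu$ for any constant $c$, because it is the conjugate function for $g-c$.

\medskip

This gives the mechanism behind Theorem \ref{thm:2}. Suppose that $g\approx0$ on a contour and $g\approx A\gg1$ on a smaller
contour inside it. Then both $v$ and $v-Au$ vary moderately on the smaller contour. So $u$ is almost constant there, and the enclosed
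dissipation $\oint u\,dv$ is small. This is a version of the flux expulsion of Weiss \cite{Weiss}.
Such a vortex surrounds a typical point on a positive fraction of all scales.

\medskip

The difficulty is to control $\int g\,du$ uniformly in $\nu$, since both $g$ and $u$ are rough.
We do so by a Poincar\'e inequality in which $r^\gamma$ takes the place of $\nu$ (Lemma \ref{lem:key}).
Its proof rests on the geometry of level lines of $\psi$, whose relevance for planar transport was stressed in \cite{IK,FP}.

\section{Proofs of the Main Results}

Squares are closed, $\ell(Q)$ is the side of $Q$, and $mQ$ is the concentric square of side $m\ell(Q)$.
We denote by $\D_r(A)$ the set of dyadic squares of side $r$ contained in $A$, and by $[g]_{\alpha,A}$ the H\"older seminorm.
In Subsection \ref{ss:strategy} we fix an exponent $\theta=\theta(\gamma)\in(0,\frac{\gamma}{10}]$. We set $\alpha=\gamma-\theta$.

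\medskip

Given $K\ge1$, we call a dyadic square $P$ of side $R$ \emph{$K$-good} if $\nu\le KR^\gamma$, if
$[\psi_<]_{\alpha,P}\le KR^{\theta}$, and if every solution in $3P$ satisfies
\begin{align}\label{poinc}
\sum_{Q\in\D_r(P)}r^\gamma\omega(Q)^2\le K\Big(\frac Rr\Big)^\theta\mu(3P)\qquad\mbox{for all dyadic }r\le R.
\end{align}

\begin{lemma}\label{lem:key}
Let $P$ be a dyadic square of side $R\in[1,2^{-10}L]$. There are a function $\mathcal{X}_P\ge1$ of the increments of $\psi$ in $3P$
and an event $\mathcal{U}_P$ such that $P$ is $\mathcal{X}_P$-good on $\mathcal{U}_P$, and for all $k$
\begin{align*}
\E\mathcal{X}_P^k\lesssim_k1,\qquad\P(\mathcal{U}_P^c)\lesssim_{\varepsilon,k}R^{-k}.
\end{align*}
Moreover, $P$ is almost surely $K_P$-good for a random variable with $\E K_P^k\lesssim_{\varepsilon,k}1$.
\end{lemma}

The second ingredient substitutes for independence across scales.

\begin{lemma}\label{lem:ind}
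There is $q=q(\gamma)\ge1$ with the following property. Fix $x\in\mathbb{R}^2$. For finitely many dyadic $r\le2^{-10}L$, let $F_r\ge0$ be a function of the
increments of $\psi$ in $\{y:\frac{r}{100}\le|y-x|\le100r\}$. Then
$\E\prod_rF_r\le\prod_r(\E F_r^q)^{1/q}$.
\end{lemma}

Both lemmas are proved in Section \ref{sec:key}. Here we deduce the theorems from them.

\medskip

We use Young's estimate \cite{Young} in dyadic form. Let $H$ be a segment of a horizontal or vertical line that contains no side of a dyadic square.
Then for smooth $U$ and $y\in H$,
\begin{align}\label{young}
\Big|\int_H(g-g(y))\,dU\Big|\lesssim[g]_{\alpha,H}\sum_{\ell(Q)\le|H|,\ |Q\cap H|>0}\ell(Q)^\alpha\osc_QU ,
\end{align}
where the sum is over dyadic squares. To see this, let $g_r$ be constant on each $Q\cap H$ with $\ell(Q)=r$, and equal to some value of $g$ on that set.
With $r_0$ the largest dyadic number not exceeding $|H|$, write $g-g(y)=(g_{r_0}-g(y))+\sum_{r<r_0}(g_r-g_{2r})$.
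The term of index $r$ is constant on each such $Q\cap H$ and is $\lesssim[g]_{\alpha,H}r^\alpha$.

\medskip

Let $P'$ be $K$-good and rescaled to unit size. For a horizontal or vertical line $\mathfrak{l}$ set
\begin{align*}
Y(\mathfrak{l})=\sum_{Q\subset P',\ Q\cap\mathfrak{l}\ne\emptyset}\ell(Q)^\alpha\omega(Q)+\nu\int_{\mathfrak{l}\cap P'}|\nabla u| .
\end{align*}
By Cauchy--Schwarz, \eqref{poinc} and $2\alpha>\gamma+\theta$,
\begin{align}\label{lines}
\int d\mathfrak{l}\,Y(\mathfrak{l})\lesssim\sum_{r\le1}r^\alpha\Big(\sum_{Q\in\D_r(P')}\omega(Q)^2\Big)^\frac12+\big(\nu\mu(P')\big)^\frac12
\lesssim\big(K\mu(3P')\big)^\frac12 .
\end{align}

\begin{lemma}\label{lem:vortex}
Let $P$ be a dyadic square of side $R$. Suppose that the squares of side $R$ tiling the frames $7P\setminus5P$ and $15P\setminus13P$ are $K$-good,
and let $y_{\rm in}$ and $y_{\rm out}$ be points in these two frames. Then every solution in $17P$ satisfies
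\begin{align}
\mu(P)&\lesssim K^2R^\frac\gamma2\,\omega(7P)\,\mu(17P)^\frac12,\label{cacc}\\
|\psi_<(y_{\rm in})-\psi_<(y_{\rm out})|\,\mu(P)&\lesssim K^4R^\gamma\mu(17P).\label{expel}
\end{align}
\end{lemma}

\begin{proof}
Rescale to $R=1$ and put $M=K^2\mu(17P)^\frac12$. Each frame is foliated by contours $\partial(mP)$.
By \eqref{lines} there are contours $\Sigma_{\rm in}$ and $\Sigma_{\rm out}$ in the two frames along which the quantities $Y$ add up to $\lesssim M/K$.
The oscillation of $g$ on each frame is $\lesssim K$. Hence \eqref{conj} and \eqref{young} give
\begin{align*}
\osc_{\Sigma_{\rm in}}\big(v-g(y_{\rm in})u\big)+\osc_{\Sigma_{\rm out}}\big(v-g(y_{\rm out})u\big)\lesssim M .
\end{align*}
By the maximum principle, the second bound also holds on $\Sigma_{\rm in}$. Subtracting, we get
\begin{align}\label{oscin}
|g(y_{\rm in})-g(y_{\rm out})|\,\omega(\Sigma_{\rm in})\lesssim M .
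\end{align}
Normalize $u$ to vanish somewhere on $\Sigma_{\rm in}$. Stokes' theorem and \eqref{young} with $U=\frac12u^2$ yield
\begin{align*}
\mu(P)\le\oint_{\Sigma_{\rm in}}u\,dv=\oint_{\Sigma_{\rm in}}(g-g(y_{\rm in}))\,dU+\nu\oint_{\Sigma_{\rm in}}u\,\partial_nu
\lesssim M\omega(\Sigma_{\rm in}).
\end{align*}
This implies \eqref{cacc}, and together with \eqref{oscin} it implies \eqref{expel}.
\end{proof}

We prove Theorem \ref{thm:2} with an exponent $\kappa_0=\kappa_0(\gamma)\in(0,1]$. All results then hold with $\kappa=\kappa_0/16$.

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $m=\lfloor\log_{32}(R/r)\rfloor$. We may assume $m\ge8$, since otherwise $\mathcal{E}=\emptyset$ will do.
For $0\le j\le m$, generation $j$ consists of the dyadic subsquares of $P_0$ of side $32^{-j}R$.
The \emph{core} of a square $\hat P$ of generation $j-1$ is the square $P$ of generation $j$ whose lower left corner is the center of $\hat P$.
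Note that $17P\subset\hat P$ and $|P|=2^{-10}|\hat P|$. Let $\beta=2^{-11}$ and define $\vartheta$ by $(2\vartheta)^\beta=\frac14$.

\medskip

\textit{Step 1 (Vortices have positive probability).}
Let $P$ be a core of generation $j\in[2,\frac m2]$, and fix points $y_{\rm in},y_{\rm out}$ in its frames.
By Lemma \ref{lem:key} there is $K=K(\gamma)$ such that, with probability at least $\frac12$, all squares $P'$ of the two frames have $\mathcal{X}_{P'}\le K$,
and $|\psi(y_{\rm in})-\psi(y_{\rm out})|\le K\ell(P)^\gamma$. Consider the event
\begin{align*}
\mathcal{V}_P=\big\{\mathcal{X}_{P'}\le K\mbox{ for all these }P',\quad\psi(y_{\rm in})-\psi(y_{\rm out})\ge(A+2)\ell(P)^\gamma\big\}.
\end{align*}
Let $h$ be a smooth cut-off equal to $(A+2+K)\ell(P)^\gamma$ on $9P$ and supported in $11P$. Adding $h$ to $\psi$ changes no $\mathcal{X}_{P'}$,
so it maps the first event into $\mathcal{V}_P$. The Cameron--Martin norm satisfies $\|h\|\lesssim A+K$, see \eqref{bump}.
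By the Cameron--Martin formula and Cauchy--Schwarz,
$\P(\mathcal{V}_P)\ge\frac14e^{-\|h\|^2}\ge p_0(\gamma,A)>0$.

We call $\hat P$ a \emph{vortex} if $\mathcal{V}_P$ and all the $\mathcal{U}_{P'}$ occur, and $|\psi_>|\le\ell(P)^\gamma$ at $y_{\rm in}$ and $y_{\rm out}$.
By \eqref{expel} we can fix $A=A(\gamma)$ such that
\begin{align}\label{core}
\mu(P)\le\vartheta\mu(\hat P)\qquad\mbox{for every vortex $\hat P$ and every solution.}
\end{align}

\textit{Step 2 (Most points lie in many vortices).}
Let $x$ be uniform in $P_0$ and independent of $\psi$. Let $T$ be the number of vortices containing $x$, and let $N$ be the number of cores $P\ni x$,
of generation in $[2,\frac m2]$, for which $\mathcal{V}_P$ occurs.
The event $\mathcal{V}_P$ depends only on increments in the closure of $17P\setminus3P$. So for fixed $x$, Lemma \ref{lem:ind} bounds $\E e^{-N}$
by one factor $(1-\frac{p_0}2)^{1/q}$ for each such core containing $x$.
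In each generation $x$ lies in a core with probability $2^{-10}$, independently of the other generations.
Hence $\E e^{-N}\le e^{-cm}$ for some $c=c(\gamma)\in(0,1]$.

All these cores have side at least $32^{m/2}$, and $\psi_>$ has bounded variance. Thus $\P(T<N)\lesssim_\varepsilon m32^{-m/2}$, and
\begin{align}\label{many}
\P(T<\tfrac12cm)\lesssim_\varepsilon e^{-cm/2}.
\end{align}

\textit{Step 3 (A weight that separates $\mu$ from Lebesgue measure).}
On a vortex let $w=\frac1{2\vartheta}$ in the core and $w=\frac12$ elsewhere. Let $\mathcal{W}(x)$ be the product of these factors over all vortices containing $x$.
By \eqref{core} and the choice of $\vartheta$,
\begin{align*}
\int_{\hat P}w\,d\mu\le\mu(\hat P),\qquad\fint_{\hat P}w^{-\beta}\le(1-2^{-10})(1+\beta)+2^{-12}\le1-2^{-12}.
\end{align*}
Factors from earlier generations are constant on $\hat P$. So by induction over the generations,
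\begin{align*}
\int_{P_0}\mathcal{W}\,d\mu\le\mu(P_0)\qquad\mbox{and}\qquad\fint_{P_0}\mathcal{W}^{-\beta}(1-2^{-12})^{-T}\le1 .
\end{align*}
Set $\mathcal{E}=\{\mathcal{W}\le e^{cm/8}\}$. The first inequality gives $\mu(P_0\setminus\mathcal{E})\le e^{-cm/8}\mu(P_0)$.
The second one shows that $\mathcal{E}\cap\{T\ge\frac12cm\}$ has volume fraction at most $\exp(-2^{-14}cm)$.
Together with \eqref{many}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
\textit{Step 1 (The effective diffusivity).}
Tile the period cell by squares $P$ of side $2^{-10}L$, and let $K$ be the largest $K_P$. The cell has $\mu$-mass $\nu L^2\lambda_L$.
Since $u(Le_1)-u(0)=L$, \eqref{poinc} gives $L^{\gamma+2}\lesssim K\nu L^2\lambda_L$.
For the converse, we test \eqref{eqg} with $u-x_1$ and find
\begin{align*}
\nu L^2(\lambda_L-1)=\int_{[0,L]^2}\psi_<\,\partial_2u .
\end{align*}
On each vertical line $u$ is periodic, so we may subtract a constant from $\psi_<$ there. By \eqref{young} and \eqref{lines}, the integral is therefore
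$\lesssim K^2L^{1+\frac\gamma2}(\nu L^2\lambda_L)^\frac12$. Thus $K^{-1}\lesssim_\varepsilon\lambda_L/L^\gamma\lesssim_\varepsilon K^4$, which yields \eqref{m1}.

\medskip

\textit{Step 2 (Moments of the local dissipation).}
Choose a dyadic $R\in[1,2^{-10}L]$ with $R\le r\le2^{11}R$. By stationarity and the triangle inequality, $S_p$ changes by a bounded factor
when its argument does. Let $P=[0,R]^2$, and let $K$ now be the largest $K_{P'}$ for $P'\in\D_R(15P)$.
We rescale by $R$ and divide $u$ by $s(R)$. In these units, the $\mu$-masses $\mathsf{e}$ of $P$ and $\hat{\mathsf{e}}$ of $17P$
are the original ones divided by $R^2L^\gamma$.

By stationarity and \eqref{m1}, $\E\mathsf{e}$ and $\E\hat{\mathsf{e}}$ are comparable to one. Moreover,
$\hat{\mathsf{e}}\le\nu(L/R)^2\lambda_L/L^\gamma$. Hence for $0<\delta<1$ and every $k$,
\begin{align}\label{Ke}
\E K^k\hat{\mathsf{e}}\le(\E\hat{\mathsf{e}})^{1-\frac\delta2}\big(\E K^{\frac{2k}\delta}\hat{\mathsf{e}}\big)^\frac\delta2\lesssim_{\varepsilon,k,\delta}(L/R)^\delta .
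\end{align}
Next, $\E\mathsf{e}^\frac12$ is the expected average of $\mathsf{e}^\frac12$ over the translates of $P$ that tile the cell.
Apply Theorem \ref{thm:2} to the cell, with small scale $R$, and use Cauchy--Schwarz separately on $\mathcal{E}$ and on its complement.
This gives
\begin{align}\label{half}
\E\hat{\mathsf{e}}^\frac12\lesssim\E\mathsf{e}^\frac12\lesssim_\varepsilon(R/L)^\frac{\kappa_0}2 .
\end{align}
By H\"older's inequality, $\E\hat{\mathsf{e}}^a\lesssim_\varepsilon(R/L)^{\kappa_0a(1-a)}$ for all $0<a<1$.

\medskip

\textit{Step 3 (Upper bounds).}
By \eqref{poinc} we have $\omega(3P)^2\lesssim K\hat{\mathsf{e}}$, so that $S_p/s^p\lesssim_p\E(K\hat{\mathsf{e}})^\frac p2<\infty$.
For $p=2$, \eqref{Ke} gives the upper bound in \eqref{m2}. For $p<2$, H\"older's inequality with $a=\frac{2+p}4$ gives
\begin{align}\label{low}
S_p/s^p\lesssim_{\varepsilon,p}(\E\hat{\mathsf{e}}^a)^\frac{p}{2a}\lesssim_{\varepsilon,p}(R/L)^{\frac{\kappa_0}8p(2-p)},
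\end{align}
which implies \eqref{m3}.

\medskip

\textit{Step 4 (Lower bounds).}
Let $\zeta\le1$ be dyadic and $Z=\|u-u(0)\|_{L^2(9P)}$. By \eqref{poinc} and averaging, there is a contour in $9P\setminus7P$ such that the dyadic squares $Q$ of side $\zeta$
meeting it satisfy $\sum\omega(Q)^2\lesssim K\zeta^{1-\gamma-\theta}\hat{\mathsf{e}}\le K\zeta^\frac14\hat{\mathsf{e}}$.
On each of them $|u-u(0)|\le\omega(Q)+Z/\zeta$. By the maximum principle, $\omega(7P)\lesssim\zeta^\frac18(K\hat{\mathsf{e}})^\frac12+Z/\zeta$.
We insert this into \eqref{cacc}, take expectations and use \eqref{Ke}:
\begin{align*}
1\lesssim_\varepsilon\E\mathsf{e}\lesssim_{\varepsilon,\delta}\zeta^\frac18(L/R)^\delta+\zeta^{-1}(L/R)^\frac\delta2(\E Z^2)^\frac12 .
\end{align*}
Taking for $\zeta$ a small multiple of $(R/L)^{8\delta}$, we get $S_2/s^2\gtrsim\E Z^2\gtrsim_{\varepsilon,\delta}(R/L)^{17\delta}$. This completes \eqref{m2}.
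For $p>2$, H\"older's inequality gives $S_p\ge S_2^{p-1}/S_1^{p-2}$. So \eqref{m4} follows from \eqref{m2} and the case $p=1$ of \eqref{low}.

Finally, we apply Theorem \ref{thm:2} to the cell with small scale $1$. If $L$ exceeds a constant, then by H\"older's inequality
\begin{align*}
\tfrac12\E|\nabla u|^2\le\E\fint_{[0,L]^2}1_{\mathcal{E}}|\nabla u|^2\lesssim_\varepsilon L^{-\kappa_0(1-\frac1p)}\big(\E|\nabla u|^{2p}\big)^\frac1p .
\end{align*}
This is \eqref{m5}. For bounded $L$ it follows from Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1}]
Tightness and nontriviality follow from \eqref{m1}. Let $\mathfrak{m}$ be a limit. By \eqref{half} and the portmanteau theorem,
$\E\mathfrak{m}(Q)^\frac12\lesssim_\varepsilon\rho^{1+\kappa_0/2}$ for dyadic squares of small side $\rho$.
So the squares of side $\rho$ with $\mathfrak{m}(Q)\le\rho^{2-\kappa_0/2}$ have expected total mass $\lesssim_\varepsilon\rho^{\kappa_0/4}$.
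This is summable over dyadic $\rho$. Hence $\mathfrak{m}$-almost every point lies, for all small $\rho$, in one of the remaining squares,
of which there are $O(\rho^{\kappa_0/2-2})$.
\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}

\subsection{Strategy of Proof}\label{ss:strategy}
Suppose that a solution obeys \eqref{poinc} on small scales, and has unit oscillation but almost no dissipation on the unit scale.
Then its level lines are almost stream lines. We show that long stream lines are too crowded to be the level lines of so regular a function.
An absorption argument turns this into \eqref{poinc}.

\medskip

We first list the properties of $\psi$ that we use. Let $Q_0=[0,1]^2$, $D=5Q_0$ and $\mathcal{R}=[1,2]\times[-2,3]$.
For a small dyadic $\rho$, we regard $\Lambda=\D_\rho(\mathcal{R})$ as a nearest-neighbor lattice, and evaluate functions at the centers of its squares.
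A \emph{crossing} is a self-avoiding path in $\Lambda$ from the leftmost to the rightmost column that meets these columns only at its ends.

Let $f$ take distinct values on $\Lambda$. We call $z\in\Lambda$ a \emph{$t$-pass} if the component $C(z)$ of $\{f>f(z)-t\}$ containing $z$
contains a crossing, and
\begin{align*}
f(z)=\max_{\text{crossings }\pi\subset C(z)}\ \min_\pi f .
\end{align*}
Thus $z$ is the lowest point on the crest of a ridge of height at least $t$. Let $n_t(f)$ be the number of $t$-passes; it is nonincreasing in $t$.

Given $\eta,\theta>0$, we call a function $f$ on $D$ \emph{$\rho$-regular} if $f$ and its three rotations by right angles about the center of $D$ satisfy the following.
\begin{itemize}
\item[(R1)] $[f]_{\gamma-\theta,D}\le\rho^{-\theta}$.
\item[(R2)] $|\{y\in Q:|f(y)-h|\le t\}|\le\rho^{-\theta}t\,r^{2-\gamma}$ for all $h\in\mathbb{R}$, $t\ge\rho$, $\rho\le r\le1$ and $Q\in\D_r(D)$.
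\item[(R3)] If $f$ oscillates by at most $\rho^{\gamma/2}$ on the union of the squares of a crossing, then the crossing has at least $\rho^{-1-\eta}$ squares.
\item[(R4)] The values of $f$ on $\Lambda$ are distinct, and $n_t(f)\le\rho^{-\theta}(1+\frac1t)$ for all $t\ge\rho$.
\end{itemize}
Roughly speaking, level sets have dimension at most $2-\gamma$, stream lines have dimension larger than one, and long stream lines carry a bounded total flux.

\begin{lemma}\label{lem:reg}
There is $\eta=\eta(\gamma)>0$ such that for all $\theta\in(0,\frac\gamma{10}]$, all $k$ and all periods $L\ge2^{10}$,
$\P(\psi\mbox{ is not $\rho$-regular})\lesssim_{\theta,k}\rho^k$.
\end{lemma}

The proof is in Subsection \ref{ss:app}. With this $\eta$ we fix
\begin{align}\label{param}
J=\Big\lceil\frac2\eta\Big\rceil,\qquad\theta=\min\Big\{\frac\gamma{10},\frac\eta{8J+4}\Big\},\qquad d_0=\Big\lceil\frac{80}\gamma\Big\rceil .
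\end{align}
The central step is deterministic.

\begin{lemma}\label{lem:det}
There is $\rho_0=\rho_0(\gamma)>0$ with the following property. Let $\rho\le\rho_0$ be dyadic and let $f$ be $\rho$-regular.
Let $g$ be smooth with $\sup_D|g-f|+[g-f]_{\alpha,D}\le\rho$, and let $0<\nu\le1$. Then every solution of \eqref{eqg} in $D$ satisfies
\begin{align}\label{det}
\omega(Q_0)^2\le\rho^\theta\sup_{r\le1}\Big(r^{\gamma+\theta}\sum_{Q\in\D_r(D)}\omega(Q)^2\Big)+\rho^{-4d_0}\mu(D).
\end{align}
\end{lemma}

\subsection{Proof of Lemmas \ref{lem:key} and \ref{lem:det}}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Write $a(Q)=\ell(Q)^\gamma\omega(Q)^2$. We have two elementary bounds:
\begin{align}\label{crude}
a(Q)\le8\sum_{Q'\text{ child of }Q}a(Q')\qquad\mbox{and}\qquad a(Q)\lesssim\varepsilon\,\ell(Q)^\gamma\mu(3Q).
\end{align}
The first holds since the four children share a point. For the second, the maximum principle gives $\omega(Q)\le\int_{\partial(mQ)}|\nabla u|$, which we average over $m\in(1,3)$.

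Let $\sigma=\min\{\frac{\theta}{4d_0},\frac{\theta^2}8\}$, and let $\rho(r)$ be the largest dyadic number not exceeding $(r/R)^\sigma$.
Let $C_0=C_0(\gamma)$ be large. Define $\mathcal{X}_0\ge C_0$ as the smallest power of two such that, whenever $r\le R/\mathcal{X}_0$ and $Q$ is a dyadic square of side $r$
with $5Q\subset3P$, the field $\psi$ rescaled from $Q$ to $Q_0$ is $\rho(r)$-regular.
By Lemma \ref{lem:reg} and a union bound, $\E\mathcal{X}_0^k\lesssim_k1$.

For $R$ above a large constant $R_0(\gamma,\varepsilon)$ we put
\begin{align*}
\mathcal{U}_P=\big\{\textstyle\sup_{3P}|\psi_>|+[\psi_>]_{\alpha,3P}\le R^{\theta^2/4}\big\},
\end{align*}
and otherwise $\mathcal{U}_P=\emptyset$. The field $\psi_>$ is stationary, and its $C^\alpha$ norm on a unit square has all moments bounded.
Hence $\P(\mathcal{U}_P^c)\lesssim_{\varepsilon,k}R^{-k}$.

\medskip

Assume $\mathcal{U}_P$ and fix a solution in $3P$. Let $M_r$ be the least constant such that $a(Q)\le M_r\mu(11Q)$ for all dyadic $Q$ of side $r$ with $11Q\subset3P$. Set
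\begin{align*}
M=\sup_{r\le R/\mathcal{X}_0}(r/R)^\theta M_r .
\end{align*}
By \eqref{crude}, $M$ is finite, and the terms with $r\le R^{\theta/2}$ are $\lesssim\varepsilon R^{-\theta/2}\le1$.

Now let $R^{\theta/2}<r\le R/\mathcal{X}_0$. After rescaling by $r$ we have $\nu\le1$, and the $C^\alpha$ norm of $\psi_>$ is at most $R^{-\theta^2/4}\le\rho(r)$.
So Lemma \ref{lem:det} applies, with $f$ and $g$ the rescalings of $\psi$ and $\psi_<$. We use the first item in \eqref{crude} to remove the top scale from the supremum, and obtain
\begin{align*}
a(Q)\lesssim\rho(r)^\theta\sup_{r'\le r/2}\Big(\frac{r'}r\Big)^\theta\sum_{Q'\in\D_{r'}(5Q)}a(Q')+\Big(\frac Rr\Big)^\theta\mu(5Q).
\end{align*}
For each $r'$, the squares $11Q'$ lie in $11Q$ and have bounded overlap. Hence $(r/R)^\theta M_r\lesssim C_0^{-\sigma\theta}M+1$.
For large $C_0$ this gives $M\lesssim1$.

For $r>R/\mathcal{X}_0$ we subdivide, at the cost of a factor $\mathcal{X}_0^3$ by \eqref{crude}. Thus $P$ is $\mathcal{X}_P$-good on $\mathcal{U}_P$ for
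$\mathcal{X}_P=C\mathcal{X}_0^4+R^{-\theta}[\psi]_{\alpha,P}$.
We set $K_P=\mathcal{X}_P$ on $\mathcal{U}_P$. On $\mathcal{U}_P^c$, \eqref{crude} allows us to take $K_P=C(\varepsilon+\nu)R+R^{-\theta}[\psi_<]_{\alpha,P}$.
The moment bounds follow from the estimate on $\P(\mathcal{U}_P^c)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:det}]
Suppose that \eqref{det} fails. We normalize $u(Q_0)=[0,1]$ and set $\delta=\rho^{d_0}$, so that
\begin{align}\label{hyp}
\sum_{Q\in\D_r(D)}\omega(Q)^2\le\rho^{-\theta}r^{-\gamma-\theta}\quad\mbox{for all dyadic }r\le1,\qquad\mu(D)\le\delta^4 .
\end{align}
We derive a contradiction for small $\rho$ in five steps.

\medskip

\textit{Step 1 (An ordered family of level lines).}
Averaging as in \eqref{lines} and using \eqref{hyp}, we find a generic $\xi\in(0,\rho)^2$ such that the horizontal and vertical lines $\mathfrak{l}$ through $\xi+\rho\mathbb{Z}^2$ satisfy
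\begin{align}\label{grid}
\sum_{\mathfrak{l}}\ \sum_{Q\subset D,\ \ell(Q)\le1,\ Q\cap\mathfrak{l}\ne\emptyset}\ell(Q)^{\frac{3\gamma}4}\omega(Q)\le\rho^{-2},
\qquad\sum_{\mathfrak{l}}\nu\int_{\mathfrak{l}\cap D}|\nabla u|\le\rho^{-2}\delta^2 .
\end{align}
We draw $\Lambda$ in the plane by placing each vertex at the point of $\xi+\rho\mathbb{Z}^2$ inside its square.

By Sard's theorem and the coarea formula, there is $c_0\in(0,\delta)$ such that all $c\in c_0+\delta\mathbb{Z}$ are regular values of $u$, are not attained on
$\xi+\rho\mathbb{Z}^2$, and satisfy
\begin{align}\label{coarea}
\nu\int_{\{u=c\}\cap D}|\nabla u|\le2\delta^3 .
\end{align}
Exactly $1/\delta$ of these levels are attained in $Q_0$. By the maximum principle no regular level line is closed, so each of these levels has an arc
from $Q_0$ to $\partial(3Q_0)$ within $3Q_0$. Its final part joins the two long sides of $\mathcal{R}$, or of one of its three rotations, at distance at least one from the short sides.
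After a rotation, we thus have $n\ge\frac1{4\delta}$ disjoint arcs $\Gamma_1,\dots,\Gamma_n$ that cross $\mathcal{R}$ from left to right.
We number them from bottom to top. Their levels $c_i$ are distinct, though not necessarily monotone in $i$.

For a dyadic $Q\subset\mathcal{R}$ let $\omega^*(Q)=\omega(3Q\cap\mathcal{R})$. If $\Gamma_i$ and $\Gamma_j$ meet $3Q$, then so do all the arcs between them. Hence
\begin{align}\label{order}
\delta|i-j|\le\omega^*(Q)\qquad\mbox{if $\Gamma_i$ and $\Gamma_j$ meet $3Q$}.
\end{align}
By \eqref{hyp},
\begin{align}\label{star}
\sum_{Q\in\D_r(\mathcal{R})}\omega^*(Q)^2\lesssim\rho^{-2\theta}r^{-\gamma}\qquad\mbox{for }\rho\le r\le1 .
\end{align}

\textit{Step 2 (Most level lines are almost stream lines).}
By \eqref{conj} and \eqref{coarea}, $v$ stays within $2\delta^3$ of a constant $v_i$ on $\Gamma_i$. For $i<n$ we set
\begin{align*}
\Psi_i=\frac{v_{i+1}-v_i}{c_{i+1}-c_i}.
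\end{align*}
Let $V_i$ be the set of vertices below $\Gamma_i$, and $\partial V_i$ the set of edges with exactly one end in $V_i$. The sets $V_i$ increase with $i$.
So for a given edge $E$, the indices $i$ with $E\in\partial V_i$ form an interval. For these $i$, let $y_i$ be the first point of $\Gamma_i$ on $E$, starting from the end in $V_i$.
These points are ordered along $E$. If $i+1$ also belongs to the interval, we integrate \eqref{conj} over $H=[y_i,y_{i+1}]$.
Since $|c_{i+1}-c_i|\ge\delta$, we obtain with \eqref{grid}
\begin{align*}
\delta|\Psi_i-g(y_i)|\le\Big|\int_H(g-g(y_i))\,du\Big|+\rho^{-2}\delta^2+4\delta^3 .
\end{align*}
Call the pair $(E,i)$ bad if $i$ is the last index of the interval, or $|H|>\delta^\frac12$, or the integral exceeds $\rho\delta$ in modulus.
There are $\lesssim\rho^{-2}$ pairs of the first kind and $\lesssim\rho^{-1}\delta^{-\frac12}$ of the second.

For the remaining pairs we sum \eqref{young}. The segments $H$ on a line do not overlap, so each square is counted at most twice per line.
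Since $\alpha-\frac{3\gamma}4\ge\frac\gamma8$, \eqref{grid} shows that the moduli of the integrals add up to $\lesssim\rho^{-3}\delta^{\gamma/16}\le\rho^2$.
So altogether there are $\lesssim\rho/\delta$ bad pairs.

Let $I$ be the set of $i<n$ that occur in no bad pair. Then $\#I\ge\frac1{5\delta}$. For $i\in I$ we have $|\Psi_i-g(y_i)|\le2\rho$ on every edge of $\partial V_i$.
By (R1),
\begin{align}\label{stream}
|f-\Psi_i|\le t_0:=\rho^{\gamma-3\theta}\qquad\mbox{within distance $10\rho$ of $\partial V_i$, for $i\in I$}.
\end{align}
The set $\partial V_i$ separates the bottom row from the top row. By planar duality it contains a sequence of edges, from the leftmost to the rightmost column,
in which consecutive edges bound a common face. Let $W_i\subset\Lambda$ be the set of corners of these faces.
Then $W_i$ is connected, contains a crossing, and meets both $V_i$ and its complement. For each square $Q\in W_i$, the arc $\Gamma_i$ meets $3Q$, and \eqref{stream} holds on $Q$.

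\medskip

\textit{Step 3 (The sequence $\Psi_i$ is Lipschitz on a large set).}
For $h\in4t_0\mathbb{Z}$, let $U(h)$ be the number of upcrossings of $[h,h+4t_0]$ by $(\Psi_i)_{i\in I}$.
If an upcrossing ends at $i$, then $f\ge h+3t_0$ on $W_i$. Between the ends $i<i'$ of two upcrossings there is $j\in I$ with $\Psi_j\le h$.
Any connected set containing $W_i$ and $W_{i'}$ contains an edge of $\partial V_j$, and $f\le h+t_0$ at the ends of that edge.
So $\{f>h+t_0\}$ has $U(h)$ distinct components, each containing a crossing with $f\ge h+3t_0$.

In each of them, take a crossing with the largest minimum, and let $z$ be the place of that minimum. Then $z$ is a $t$-pass for $t=f(z)-h-t_0\ge2t_0$.
For a given $z$, the values of $t$ that arise from different $h$ are at least $4t_0$ apart, so the $l$-th smallest is at least $2lt_0$.
They are all $\lesssim\rho^{-\theta}$ by (R1). Hence (R4) gives
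\begin{align*}
t_0\sum_hU(h)\le t_0\sum_{1\le l\lesssim\rho^{-\theta}/t_0}n_{2lt_0}(f)\lesssim\rho^{-2\theta}.
\end{align*}
The same bound holds for downcrossings, since there is at most one more of them for each of the $\lesssim\rho^{-\theta}/t_0$ relevant $h$.

We place a mass $4t_0$ at the end of every up- and downcrossing. This defines a measure $\mathfrak{n}$ on the integers with total mass $\lesssim\rho^{-2\theta}$, such that
$|\Psi_i-\Psi_j|\le\mathfrak{n}([i,j])+8t_0$ for $i<j$ in $I$. By the Hardy--Littlewood inequality, the maximal function of $\mathfrak{n}$ exceeds $\rho^{-3\theta}\delta$ at
$\lesssim\rho^\theta/\delta$ indices only. So there is $I'\subset I$ with $\#I'\ge\frac1{6\delta}$ and
\begin{align}\label{lip}
|\Psi_i-\Psi_j|\lesssim\rho^{-3\theta}\big(\delta|i-j|+\rho^\gamma\big)\qquad\mbox{for }i,j\in I' .
\end{align}

\textit{Step 4 (The level lines occupy few squares).}
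Let $\mathcal{Z}=\bigcup_{i\in I'}W_i$. We count it by separating squares of large and small oscillation, in the spirit of the restriction theorems in \cite{ABMP}.
Choose dyadic $r_j$ within a factor two of $\rho^{j/J}$, with $r_0=1$ and $r_J=\rho$.
Let $N_j$ be the number of squares in $\D_{r_j}(\mathcal{R})$ that contain a square of $\mathcal{Z}$. Call such a square $Q$ light if $\omega^*(Q)\le r_{j+1}^\gamma$, and heavy otherwise.

Let $Q$ be light. By \eqref{order}, \eqref{lip}, \eqref{stream} and (R1), $f$ stays within $C\rho^{-3\theta}r_{j+1}^\gamma$ of one constant
on all the subsquares of $Q$ that are counted in $N_{j+1}$. By (R2), there are $\lesssim\rho^{-4\theta}(r_j/r_{j+1})^{2-\gamma}$ of them.

By \eqref{star} there are $\lesssim\rho^{-2\theta}r_{j+1}^{-3\gamma}$ heavy squares, each with $\lesssim\rho^{-2/J}$ subsquares.
Since $\gamma\le\frac12$, we have $3\gamma\le2-\gamma$, and therefore
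\begin{align}\label{cover}
N_{j+1}r_{j+1}^{2-\gamma}\lesssim\rho^{-4\theta}N_jr_j^{2-\gamma}+\rho^{-2\theta-\frac2J}.
\end{align}
Iterating $J$ times from $N_0\le5$, we find $\#\mathcal{Z}=N_J\lesssim\rho^{\gamma-2-4J\theta-\frac2J}$.

\medskip

\textit{Step 5 (Conclusion).}
Since $2t_0\le\rho^{\gamma/2}$, (R3) shows that $\#W_i\ge\rho^{-1-\eta}$ for $i\in I'$.
By \eqref{order}, a square $Q\in\Lambda$ belongs to at most $1+\omega^*(Q)/\delta$ of the sets $W_i$. Hence, by Cauchy--Schwarz, \eqref{star} and Step 4,
\begin{align*}
\rho^{-2-2\eta}\lesssim\Big(\delta\sum_{i\in I'}\#W_i\Big)^2\le\#\mathcal{Z}\sum_{Q\in\Lambda}(\omega^*(Q)+\delta)^2\lesssim\rho^{-2-(4J+2)\theta-\frac2J}.
\end{align*}
By \eqref{param} the right-hand side is at most $\rho^{-2-\frac32\eta}$. This is absurd for small $\rho$.
\end{proof}

\subsection{Appendix: Estimates on the Gaussian Stream Function}\label{ss:app}
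It remains to prove Lemmas \ref{lem:ind} and \ref{lem:reg}. All constants are uniform in the period.
We have $\E|\psi(x)-\psi(y)|^2\lesssim|x-y|^{2\gamma}$. So local H\"older seminorms of any order below $\gamma$ have all moments, which settles (R1).

Modulo constants, the Cameron--Martin norm is given by $\|h\|^2=\int_{[0,L]^2}||\nabla|^{1+\gamma}h|^2$.
It is comparable to the Gagliardo seminorm $[\nabla h]_{H^\gamma}$. For a fixed test function $\varphi$ whose rescaled support fits into the torus, interpolation gives
\begin{align}\label{bump}
\|\varphi(\cdot/w)\|\lesssim_\varphi w^{-\gamma}.
\end{align}
Shifting by a bump around $y$ yields local nondeterminism, as in Pitt \cite{Pitt}:
\begin{align}\label{lnd}
{\rm Var}\big(\psi(y)-\psi(y_0)\,\big|\,\psi(y_j)-\psi(y_0),\ 1\le j\le m\big)\gtrsim\min_{0\le j\le m}\min\{1,|y-y_j|\}^{2\gamma}.
\end{align}

\textit{Argument for Lemma \ref{lem:ind}.}
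We use the Gaussian Brascamp--Lieb inequality in the form of \cite[Theorem 1(i)]{CDP}. It states that if centered, jointly Gaussian vectors $X_1,\dots,X_m$ have
block covariance $(T_{ij})\le q\,{\rm diag}(T_{ii})$, then $\E\prod_iF_i(X_i)\le\prod_i(\E F_i(X_i)^q)^{1/q}$ for all $F_i\ge0$.
By martingale convergence this extends to infinite families $X_i$.
In our setting the hypothesis reads $\sum_r\|\Pi_rh\|^2\le q\|h\|^2$, where $\Pi_r$ is the orthogonal projection associated with the increments in the $r$-th annulus.

Now $\Pi_rh$ has the least norm among the functions that have the same increments as $h$ in this annulus.
Let $\chi_r$ be a cut-off for the annulus, supported in $A_r=\{\frac r{200}\le|y-x|\le200r\}$, and let $h_r$ be the mean of $h$ on $A_r$. By Poincar\'e's inequality,
\begin{align*}
\|\Pi_rh\|^2\le\|\chi_r(h-h_r)\|^2\lesssim[\nabla h]_{H^\gamma(A_r)}^2+\int_{A_r}dy\,\frac{|\nabla h|^2}{|y-x|^{2\gamma}} .
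\end{align*}
The $A_r$ have bounded overlap. Since $2\gamma<2$ and $\nabla h$ has mean zero, the fractional Hardy inequality bounds the sum over $r$ by $C\|h\|^2$.

\medskip

\textit{Argument for (R2).}
We may assume $t\le1$. Normalize $\psi$ to vanish at a point $y_0$ at distance one from $D$. By \eqref{lnd}, the joint density of $\psi(y_1),\dots,\psi(y_k)$ is at most
$\prod_iC\min\{1,\min_{j<i}|y_i-y_j|\}^{-\gamma}$. Integrating over $Q^k$ gives
\begin{align*}
\E|\{y\in Q:|\psi(y)-h|\le t\}|^k\lesssim_k(t\,r^{2-\gamma})^k .
\end{align*}
On the event (R1), and up to a constant factor, it suffices to treat dyadic $t$ and $h\in\rho\mathbb{Z}$ with $|h|\le1/\rho$.
The number of triples $(Q,t,h)$ is then polynomial in $1/\rho$, and Markov's inequality concludes.

\medskip

\textit{Argument for (R3).}
The idea, due to Aizenman and Burchard \cite{AB}, is that a short path must be straight on many scales around some point.
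Fix an integer $N_0\ge1+10/\gamma$ and let $N=4N_0$. For $\beta\le\frac1{10}$, call $(x,r)$ \emph{flat} if the annulus $\{\frac r8\le|y-x|\le9r\}$ contains
an arithmetic progression $z_1,\dots,z_{N_0}$ with step at least $r/N$, for which there are points $z_l'$ with
\begin{align*}
|z_l'-z_l|\le\beta r\qquad\mbox{and}\qquad|\psi(z_l')-\psi(z_1')|\le\beta r^\gamma\qquad\mbox{for all }l .
\end{align*}
To bound the probability of this event, rescale to $r=1$. Up to an event of probability $\lesssim\beta$, the local H\"older seminorm of order $\frac{3\gamma}4$ is at most $\beta^{-\gamma/4}$.
In that case we round the progression to $\beta\mathbb{Z}^2$, which leaves $\lesssim\beta^{-4}$ choices. On the rounded progression $\psi$ oscillates by $\lesssim\beta^{\gamma/2}$.
By \eqref{lnd}, this has probability $\lesssim\beta^5$ for each choice. We can thus fix $\beta=\beta(\gamma)$ such that $\P((x,r)\mbox{ is flat})\le N^{-8q}$.

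For small $t$, let $\mathcal{A}(t)$ be the event that some path in $\{\frac14\le|y|\le\frac12\}$ joins the two boundary circles, has length at most $t^{-\eta_0}$,
and has $\osc\psi\le t$ along it. We claim that for a suitable $\eta_0=\eta_0(\gamma)>0$,
\begin{align}\label{At}
\P(\mathcal{A}(t))\lesssim t .
\end{align}

Given such a path $\pi_0$, define $\pi_{i+1}$ by cutting $\pi_i$ into $N$ pieces of equal length and keeping one with the longest chord.
Let $d_i$ be the chord length of $\pi_i$, and let $x$ be the common point of all $\pi_i$.
Then $N^id_i$ is nondecreasing and lies in $[\frac14,t^{-\eta_0}]$. With $\zeta=\beta^2/12$, call $i$ \emph{straight} if
\begin{align*}
N^jd_j\le(1+\zeta)^{j-i}N^id_i\qquad\mbox{for all }j>i .
\end{align*}
The other indices are covered greedily by disjoint intervals $[i,j)$ that violate this inequality. So there are at most $\ln(4t^{-\eta_0})/\ln(1+\zeta)$ of them.
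Let $n$ be the largest integer with $\beta(N^{-n}/8)^\gamma\ge t$. If $\eta_0$ and $t$ are small, then at least $n/2$ indices $i<n$ are straight.

Let $i<n$ be straight and let $r\in(d_i/2,d_i]$ be dyadic. Different straight indices give different $r\in[N^{-n}/8,1]$.
The $N$ chords of the pieces of $\pi_i$ have length at most $(1+\zeta)d_i/N$, and their sum has length $d_i$.
Expanding their variance shows that the division points lie within $\sqrt{3\zeta}\,d_i\le\beta r$ of the progression that divides the chord of $\pi_i$ evenly.
Also, $x$ lies within $\sum_{j>i}Nd_j\le3d_i$ of the initial point of $\pi_i$.
The quarter of the chord at the end farther from $x$ is thus at a distance between $r/4$ and $8r$ from $x$.
It follows that $(x',r)$ is flat, where $x'$ is a point of $\frac1{100}N^{-n}\mathbb{Z}^2$ nearest to $x$.

There are $\lesssim N^{2n}$ choices for $x'$ and $\lesssim N^n$ choices for the set of scales. By Lemma \ref{lem:ind},
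$\P(\mathcal{A}(t))\lesssim N^{3n}N^{-4n}\lesssim t$, which is \eqref{At}.

Finally, fix $m$. Consider a path in $D$ of diameter at least $\frac12$ and length at most $t^{-\eta_0/2}$, along which $\osc\psi\le t^2$.
For some $x_0\in2^{-m-6}\mathbb{Z}^2$ it traverses the annuli $\{\frac r4\le|y-x_0|\le\frac r2\}$ with $r=2^{-2},\dots,2^{-m-1}$.
If $t$ is small in terms of $m$, then the rescaled event $\mathcal{A}(t)$ occurs in each of them. By Lemma \ref{lem:ind} and \eqref{At}, this has probability $\lesssim_mt^{m/q}$.
Taking $t=\rho^{\gamma/4}$, we obtain (R3) with $\eta=\gamma\eta_0/8$.

\medskip

\textit{Argument for (R4).}
The values of $\psi$ on $\Lambda$ are almost surely distinct. If there are many ridges, then most of them are narrow in many places,
and a small bump at any such place moves the pass there. But each ridge has only one pass.
To quantify this we differentiate the height of a pass with respect to the field. This is a variant of Russo's formula, used for crossing thresholds of Gaussian fields in \cite{MRV}.

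Let $t\le\rho^{\theta/2}$ and write $n_t=n_t(\psi)$. We claim that
\begin{align}\label{russo}
\E n_t^k\lesssim_{\theta,k}t^{-k}+t^\frac\gamma2\,\E n_{t/2}^k .
\end{align}
The sets $C(z)$ of distinct $t$-passes are disjoint. Otherwise the one of the lower pass would contain the other, and with it a better crossing.
In particular $n_t\le5/\rho$, so we may assume $t\ge\rho$ in \eqref{russo}.

Set $a=t^{\gamma-\gamma^2/8}$ and $w=t^{1-\gamma/4}$. For $\iota\in w\mathbb{Z}^2$ near $\mathcal{R}$, let $0\le\varphi_\iota\le1$ be a bump equal to one on $\iota+[-2w,2w]^2$
and supported in $\iota+[-3w,3w]^2$. By \eqref{bump}, $\|a\varphi_\iota\|\lesssim t^{\gamma^2/8}$.
Let $\mathcal{G}$ be the event that $\psi$ oscillates by at most $a$ on every segment of length $t$ in $D$,
and that all Wiener integrals $\langle\psi,a\varphi_\iota\rangle$ have modulus at most one. Then $\P(\mathcal{G}^c)\lesssim_{\theta,k}\rho^k$, and the Cameron--Martin formula gives
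\begin{align}\label{cm}
\E\big[1_{\mathcal{G}}F(\psi-\tau\varphi_\iota)\big]\lesssim\E F(\psi)\qquad\mbox{for }F\ge0\mbox{ and }0\le\tau\le a .
\end{align}

Assume $\mathcal{G}$ and $n:=n_t\ge50/t$. Choose a crossing in each $C(z)$, and number the passes $z_1,\dots,z_n$ so that these crossings are ordered from bottom to top.
On an interior column, the lowest points $y_j$ of the crossings are then increasing. Every crossing in $C(z_j)$ separates the two neighboring crossings, so it meets
the segment $[y_{j-1},y_{j+1}]$. Since this segment leaves $C(z_j)$, it contains a vertex with $\psi\le\psi(z_j)-t$.
The lengths of the segments add up to at most $10$. So at least $n/2$ of them are \emph{short}, meaning of length at most $t$.
On a short segment, $\psi\le\psi(z_j)-t+a$.

Fix $\gtrsim1/w$ interior columns at mutual distance at least $7w$. Let $m_\iota$ be the number of passes that have a short segment on one of these columns inside $\{\varphi_\iota=1\}$.
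Each bump meets at most one of the columns, so
\begin{align}\label{miota}
\sum_\iota m_\iota\gtrsim n/w .
\end{align}

Fix $\iota$ and write $\psi_\tau=\psi-\tau\varphi_\iota$. For each $t$-pass $z$ of $\psi$ let
\begin{align*}
T_z(\tau)=\max_{\text{crossings }\pi\subset C(z)}\min_\pi\psi_\tau,\qquad\tau_z=\inf\{\tau\ge0:T_z(\tau)\le\psi(z)-\tfrac t2\},
\end{align*}
where $C(z)$ still refers to $\psi$. The function $T_z$ is continuous and piecewise linear.
For all but finitely many $\tau$ it is attained at a unique vertex $z_\tau\in C(z)$, and $T_z'=-\varphi_\iota(z_\tau)$.
For $\tau<\tau_z$, the component of $\{\psi_\tau>T_z(\tau)-\frac t2\}$ containing $z_\tau$ lies in $C(z)$. Hence $z_\tau$ is a $\frac t2$-pass of $\psi_\tau$.
If $\tau_z$ is finite, then $z_\tau\in{\rm supp}\,\varphi_\iota$ for a set of $\tau<\tau_z$ of measure at least $\frac t2$.

The $m_\iota$ passes counted above have $\tau_z\le a$. Let $\tau_*$ be the minimum of $a$ and the $\lceil n/2\rceil$-th smallest $\tau_z$.
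Then at least $m_\iota/2$ passes have $\tau_z\le\tau_*$, while $n_{t/2}(\psi_\tau)\ge n/2$ for almost all $\tau<\tau_*$.
Writing $n^\iota_{t/2}$ for the number of $\frac t2$-passes in ${\rm supp}\,\varphi_\iota$, we conclude that
\begin{align*}
\frac t4\,m_\iota\Big(\frac n2\Big)^{k-1}\le\int_0^ad\tau\,n^\iota_{t/2}(\psi_\tau)\,n_{t/2}(\psi_\tau)^{k-1}.
\end{align*}
We take expectations using \eqref{cm}, and sum over $\iota$ using \eqref{miota} and $\sum_\iota n^\iota_{t/2}\lesssim n_{t/2}$. This gives
\begin{align*}
\E\big[1_{\mathcal{G}}1_{\{n_t\ge50/t\}}n_t^k\big]\lesssim_k\frac{aw}t\,\E n_{t/2}^k .
\end{align*}
Since $aw/t\le t^{\gamma/2}$, \eqref{russo} follows.

We iterate \eqref{russo} $\lceil4k/(\theta\gamma)\rceil$ times and close the iteration with the bound $5/\rho$. This yields $\E n_t^k\lesssim_{\theta,k}t^{-k}$.
By Markov's inequality, outside an event of probability $\lesssim_{\theta,k}\rho^k$ we have $n_t\le\rho^{-\theta/4}/t$ for all dyadic $t\in[\rho,\rho^{\theta/2}]$.
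Since $n_t$ is monotone in $t$, this implies (R4) for small $\rho$. The law of $\psi$ is invariant under the rotations in the definition of regularity, so Lemma \ref{lem:reg} is proved.

\end{document}
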